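# Deterministic $(\Delta+1)$-Coloring of Graph Streams in $O(\log\log\Delta)$ Passes

Claude

*Autonomous unpublished manuscript*

## Abstract

With randomness, one semi-streaming pass suffices to $(\Delta+1)$-color a graph of maximum degree $\Delta$. Without it, one pass is not enough even for $\mathrm{poly}(\Delta)$ colors. The best deterministic algorithms take $O(\log\Delta\log\log\Delta)$ passes for $\Delta+1$ colors (Assadi, Chakrabarti, Ghosh, and Stoeckl, PODS 2023) and $O(\sqrt{\log\Delta})$ passes for $O(\Delta)$ colors (Chechik, Chen, and Zhang, ICALP 2026). We improve both bounds exponentially.

- We give a deterministic semi-streaming algorithm that finds a $(\Delta+1)$-coloring in $O(\log\log\Delta)$ passes.
- For large $\Delta$, if no vertex set is close to a $(\Delta+1)$-clique, the same resources suffice for $\Delta-\Delta/\mathrm{polylog}\,\Delta$ colors.

## 1 Introduction

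A semi-streaming algorithm reads the edges of an $n$-vertex graph in adversarial order and has $\tilde O(n)=n\cdot\mathrm{polylog}\,n$ bits of memory. Coloring shows how much randomness can matter in this model. Assadi, Chen, and Khanna [ACK19] gave a randomized one-pass algorithm for $(\Delta+1)$-coloring. Assadi, Chen, and Sun [ACS22] proved that a deterministic one-pass algorithm needs $\exp(\Delta^{\Omega(1)})$ colors.

Additional passes can replace randomness, but all known ways of doing so with $O(\Delta)$ colors need $\log^{\Omega(1)}\Delta$ passes. This leaves two questions, raised in [ACGS23] and [CCZ26] respectively.

1. *What is the deterministic pass complexity of $(\Delta+1)$-coloring?*
2. *What is it when $O(\Delta)$ colors are allowed?*

We give a doubly logarithmic upper bound for both.

### 1.1 Our Contributions

**Theorem 1.** *A deterministic algorithm can $(\Delta+1)$-color any $n$-vertex graph of maximum degree $\Delta$ using $\tilde O(n)$ bits of space and $O(\log\log\Delta)$ passes over its edges.*

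| Source | Colors | Passes |
|---|---|---|
| [ACS22] | $O(\Delta)$ | $O(\log\Delta)$ |
| [ACGS23] | $\Delta+1$ | $O(\log\Delta\log\log\Delta)$ |
| [CCZ26] | $(1+\eta)\Delta$ | $O(\eta^{-1}\sqrt{\log\Delta})$ |
| Theorem 1 | $\Delta+1$ | $O(\log\log\Delta)$ |

The proof passes through a result on coloring with fewer than $\Delta$ colors. A *$\delta$-near-clique* is a set of at most $\Delta+1$ vertices spanning at least $(1-\delta)\Delta^2/2$ edges.

**Theorem 2.** *Let $n$ be large and $\Delta\ge\log^{C_0}n$, for a suitable constant $C_0$. A graph with degrees at most $\Delta$ and no $(1/\log\Delta)$-near-clique can be colored deterministically with $\Delta-\Delta/\log^{13}\Delta$ colors, in $\tilde O(n)$ space and $O(\log\log\Delta)$ passes.*

The space bounds include all working memory. Unlike the algorithm of [ACGS23], ours use exhaustive search and take exponential time, and we do not treat list coloring. We also prove no matching lower bound: whether a constant number of passes suffices remains open.

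### 1.2 Related Work

Randomized one-pass algorithms now reach $\Delta$ colors [AKM22] and $\Delta-1$ colors [FH26], under the hypotheses of the theorems of Brooks and Reed. The closest deterministic work is [CCZ26]. Its authors note that squaring the uncolored fraction in every round would give $O(\log\log\Delta)$ passes. They identify the obstacle as finding an available color for each vertex, which is a missing item problem [Sto23]. We avoid that problem by reducing the spectral radius of the uncolored graph, so that each round can afford a new palette.

Several of our ingredients have earlier sources.

- Hashing vertices into buckets with separate palettes appears in [BG18]. Choosing a hash function by counting conflicts appears in [ACS22].
- Our selection lemma combines merge-and-reduce sampling [BCEG07] with an argument in the style of Newman [New91]. Merge-and-reduce also derandomizes the shortest-path algorithm of [AHS25].
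- Our random-order arguments are variants of the Caro–Wei bound and of its extension in [AKSe87].
- Sparse–dense decompositions, and pairing non-neighbors inside dense parts, are standard [MR02, ACK19]. Trying a random permutation of colors in a dense part follows [HKMT21].
- Removing frequent neighbor colors to obtain concentration is an idea of [CCZ26].

## 2 Preliminaries

**Notation.** We assume that $n$ is large and $\Delta\ge\log^{C_0}n$, since otherwise the graph fits in memory. The constant $C_0$ is chosen last. One pass determines $\Delta$. Put $\xi=1/\log\Delta$. "W.h.p." means with probability $1-n^{-c}$, for any desired constant $c$.

Contracting pairs of vertices will create edge multiplicities up to 4. Neighborhoods are then multisets, and all counts include multiplicity. We write $\lambda(W)$ for the largest adjacency eigenvalue of $G[W]$. Every subgraph of $G[W]$ has average degree at most $\lambda(W)$, so $\lfloor\lambda(W)\rfloor+1$ colors suffice for $G[W]$. A color is *fresh* if no vertex has it yet.

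**Seeds and Systems.** We describe random experiments by uniformly random seeds $\omega\in\{0,1\}^{\tilde O(n)}$. An *item* is an edge, or an edge with a chosen direction. A *system* with parameters $\rho,M,\Lambda\ge1$ consists of the following.

- A set $J$ of coordinates. Each item $e$ involves a set $J(e)$ of at most $\rho$ of them, and $d_j$ denotes the number of items involving $j$.
- Known *budgets* $B_j\ge\max\{1,d_j/M\}$.
- An index set $Z$ with $|Z|\le2^\Lambda$.
- For each seed $\omega$ and each $z\in Z$, *targets* $\tau_j$ and a rule declaring items *active*. An active item has a function $\varphi_e(y)$ of $y\in\mathbb R_{\ge0}^J$. This function is homogeneous of degree one, depends only on $J(e)$, and is $\rho$-Lipschitz in the $\ell_1$ norm.

The rules, functions and targets must be computable from $e,\omega,z$ and the current memory. Let $\Phi$ be the sum of $\varphi_e$ over active items, and let $a_j$ count the active items involving $j$. A seed is *good* if, for every $z$,
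$$a_j\le B_j\ \text{ for all } j,\qquad \Phi(y)\le\sum_j\tau_jy_j\ \text{ for all } y\ge0.$$
We may also require *side conditions*, meaning conditions that can be checked without the stream.

**Useful Lemmas.** Appendix A contains the proofs of the next two lemmas.

**Lemma 2.1 (Selection).** *Let $0<\varepsilon\le 1$. If at least $2/3$ of the seeds are good, one deterministic pass finds a seed that meets the side conditions and satisfies, for all $z$, $j$ and $y\ge0$,*
$$a_j\le2B_j,\qquad\Phi(y)\le\sum_j(\tau_j+\varepsilon B_j)y_j.$$
*Afterwards, $\Phi(y)$ can be estimated within $\varepsilon\sum_jB_jy_j$. The space is $\tilde O(n)+|J|M\Lambda\cdot\mathrm{poly}(\rho\log n/\varepsilon)$. A constant number of systems may be imposed on the same seed.*

Usually the $\varphi_e$ are linear. Each coordinate then has a weighted count of edges, and the lemma keeps that count below $\tau_j+\varepsilon B_j$.

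A *transversal* of a square table picks one cell from each row and each column.

**Lemma 2.2.** *Take independent uniform transversals of some tables with entries in $[0,\theta]$, and let $X$ be the sum of the chosen entries. W.h.p., $X\le(1+\varepsilon)\mathbb EX+O(\theta\varepsilon^{-2}\log n)$.*

We also use the Misra–Gries algorithm [MG82]. With $k$ counters, it lists at most $k$ elements of a stream, including all those of relative frequency above $1/k$.

Finally, for $0<\kappa<1$ define $\psi_\kappa(a,b)=\min_{\kappa\le r\le1/\kappa}(ra+b/r)$. This function is homogeneous and $(1/\kappa)$-Lipschitz, and
$$2\sqrt{ab}\le\psi_\kappa(a,b)\le2\sqrt{ab}+\kappa(a+b).\tag{1}$$

## 3 Coloring Graphs Without Near-Cliques

### 3.1 High-Level Organization

With $M\approx\Delta$, Lemma 2.1 can control about $n/\Delta$ counts of conflicts. That is too few to protect every vertex. We show that it is enough to protect $\tilde O(n/\Delta)$ sets, called *tests*, because these sets control the spectral radius of every induced subgraph.

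This gives a step that spends $Q$ colors and reduces the spectral radius from $\lambda$ to about $\lambda^2/4Q$. With $Q=\lambda/2$, the step halves $\lambda$ and wastes almost nothing. With $Q\gg\lambda$, it gives doubly exponential progress. A separate opening step uses the absence of near-cliques to save the colors needed for the second regime.

### 3.2 Shrinking the Spectral Radius

In this subsection, $G[U_0]$ has degrees at most $D$. All algorithms use $\tilde O(n)+|U_0|\,\mathrm{poly}(\log n/\varepsilon)$ space.

**Lemma 3.1 (Tests).** *After one pass, we can estimate the number of edges in any $W\subseteq U_0$ within $\varepsilon D|W|$. We can also find a family $\mathcal T$ of multisets, each of size at most $D$, such that*
$$\lambda(W)\le\max_{T\in\mathcal T}|T\cap W|+\varepsilon D\qquad\text{for all }W\subseteq U_0.\tag{2}$$
*For some $\rho=\mathrm{poly}(\log n/\varepsilon)$, each vertex occurs at most $\rho$ times in $\mathcal T$, and $|\mathcal T|\le\rho(|U_0|/D+1)$.*

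*Proof.* Apply Lemma 2.1 with vertices as coordinates, $M=1$, budgets $D$, trivial targets, and $\varphi_{uv}=\psi_\varepsilon(y_u,y_v)$. Substituting $y_v=x_v^2$ and using (1), we can estimate $x^{\mathsf T}Ax$ within $O(\varepsilon)D\|x\|^2$ for all $x\ge0$, where $A$ is the adjacency matrix. This estimates edge counts and every $\lambda(W)$. After rescaling $\varepsilon$, it is therefore enough to show that $\mathcal T$ exists, since exhaustive search can then find it.

Let $\eta=c\varepsilon^3$ for a small constant $c$. Let $\pi=C\log n/(\eta^2D)$ and $p=C\pi\log n/\eta$ for a large constant $C$. If $p\ge1$, take all neighborhoods as tests. Otherwise sample $S\subseteq U_0$ at rate $p$, and take the neighborhoods of the vertices of $S$. The size bounds hold w.h.p.

For $F\subseteq U_0$ and $j\ge1$, let $X(F,j)=\{w:|N(w)\cap F|\ge j\}$. By a union bound, w.h.p. every such set that avoids $S$ has size $O(|F|\log n/p)$. Fix such an $S$.

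Fix $W$, put $\mu=\max_T|T\cap W|$, and let $Y\subseteq W$. Sampling $Y$ at rate $\pi$ shows that some $F\subseteq Y$ has $|F|\le2\pi|Y|$ and
$$\bigl||N(w)\cap F|/\pi-|N(w)\cap Y|\bigr|\le\eta D/3\quad\text{for all }w.$$
The set $X(F,\lceil\pi(\mu+\eta D/2)\rceil)$ avoids $S$. It contains every vertex with more than $\mu+\eta D$ neighbors in $Y$. Hence there are at most $\eta|Y|$ such vertices.

Now let $x\ge0$ be a unit vector on $W$, and put $\kappa=\varepsilon/10$. Edges whose endpoint values differ by a factor above $1/\kappa$ contribute at most $2\kappa D$ to $x^{\mathsf T}Ax$. On the other edges, use $2x_ux_v\le x_u^2+x_v^2$. If $x_v\in[2^i,2^{i+1})$, these edges lead from $v$ into $Y_i=\{u:x_u\ge\kappa2^i\}$. Thus
$$x^{\mathsf T}Ax\le2\kappa D+\mu+\eta D+\eta D\sum_i4^{i+1}|Y_i|\le\mu+\Bigl(2\kappa+\eta+\frac{6\eta}{\kappa^2}\Bigr)D\le\mu+\varepsilon D.\qquad∎$$

**Lemma 3.2 (Coloring step).** *Let $U\subseteq U_0$, $\lambda(U)\le\lambda\le D$ and $\varepsilon D\le Q\le D$. Suppose $D\ge(\log n/\varepsilon)^{C}$ for a large constant $C$. Two passes and $Q$ fresh colors suffice to color all of $U$ except a set $U'$ with*
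$$|U'|\le\Bigl(\frac{\lambda}{4Q}+\varepsilon\Bigr)|U|,\qquad|T\cap U'|\le\frac{\lambda}{4Q}|T\cap U|+\varepsilon D\quad(T\in\mathcal T).$$

*Proof.* Assume $|U|>Q$, as otherwise every vertex can get its own color. Restrict the tests to $U$, and add $U$ itself as a test. Set $N_U=|U|$, and $N_T=D$ for the other tests. Let $\kappa=c\varepsilon^2$, let $q=\mathrm{poly}(\log n/\varepsilon)$ be large, and let $M=\lfloor Q/q\rfloor$. For weights $y\ge0$ on the tests, write $f_v=\sum_{T\ni v}y_T$.

*Choosing buckets.* Hash $U$ randomly into $M$ buckets, and let $H$ consist of the edges inside buckets. These edges are active, with $\varphi_{uv}=\psi_\kappa(f_u,f_v)$.

For the analysis, take $w>0$ with $Aw\le\lambda w$ on $G[U]$, using a Perron vector in each component. Let $r_{uv}$ be $w_v/w_u$ clipped to $[\kappa,1/\kappa]$. Then $r_{vu}=1/r_{uv}$ and $\sum_{v\in N(u)}r_{uv}\le\lambda+\kappa D$. Consequently
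$$\Phi(y)\le\sum_Ty_TX_T,\quad\text{where }X_T=\sum_{u\in T}\sum_{v\in N_H(u)}r_{uv}\ \text{ and }\ \mathbb EX_T\le\frac{(\lambda+\kappa D)|T|}{M}.$$

Split the edges into $2D$ matchings. Within one matching, edges enter $H$ independently. Since $N_T/M\ge q$, Chernoff's bound shows that w.h.p. each matching contributes at most its mean plus $2\kappa N_T/M$ to $X_T$. The same argument bounds the number of active edges at $T$ by $B_T=2DN_T/M$. As a side condition, require each bucket to contain at most $2N_T/M$ elements of $T$.

Lemma 2.1 and (1) now give buckets such that, for all $y\ge0$,
$$\sum_{uv\in H}2\sqrt{f_uf_v}\le\frac1M\sum_Ty_T\bigl(\lambda|T|+O(\kappa)DN_T\bigr).\tag{3}$$
The space bound holds because $M\le\min\{D,|U|\}$. The graph $H$ has $O(q|U|/\varepsilon)$ edges, and the second pass stores it.

*Coloring the buckets.* Fix $y>0$, and put $p_v=\sqrt{f_v}$ and $\nu_v=\sum_{u\in N_H(v)}p_u/p_v$. Give $v$ the time $s_v/p_v$, with $s_v$ uniform in $[0,1]$. Keep $v$ if fewer than $q$ of its $H$-neighbors are earlier. The kept vertices induce a $q$-colorable subgraph of $H$.

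Given $s_v$, the number of earlier neighbors is a sum of independent indicators with mean at most $s_v\nu_v$. By Chebyshev's inequality and $(1-x)_+\le1/(4x)$,
$$\Pr[v\text{ is not kept}]\le\Bigl(1-\frac{(1-\kappa)q}{\nu_v}\Bigr)_++\frac1{\kappa^2q}\le\frac{\nu_v}{4(1-\kappa)q}+\frac1{\kappa^2q}.$$
The sum $\sum_vf_v\nu_v$ is the left side of (3). So some outcome $U'$ has
$$\sum_Ty_T|T\cap U'|\le\sum_Ty_T\Bigl(\frac{\lambda|T|}{4Q}+\frac{\varepsilon N_T}2\Bigr).$$

This holds for every $y>0$. By the minimax theorem, one distribution over outcomes satisfies $\mathbb E|T\cap U'|\le\lambda|T|/4Q+\varepsilon N_T/2$ for all $T$. Draw from it independently for each bucket. By Hoeffding's inequality, w.h.p. each deviation is $O(N_T\sqrt{\log n/M})\le\varepsilon N_T/2$. Exhaustive search finds such an outcome, and each bucket receives its own $q$ colors. ∎

Fix $N=\tilde O(n)$ and a large constant $C_1$. Call $U$ *$\beta$-thin* if $G[U]$ has degrees at most $D$, $\lambda(U)\le\beta^2D$, and $|U|\le\beta^{C_1}N$.

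**Lemma 3.3 (Squaring).** *Let $U$ be $\beta$-thin, where $1/D\le\beta\le1/4$. With $O(1)$ passes, $\tilde O(n)$ space and $O(\beta D)$ fresh colors, we can either color $U$ completely or leave a $\beta^2$-thin set with $\beta^2\ge1/D$. Repetition therefore colors $U$ with $O(\beta D)$ colors in $O(\log\log D)$ passes.*

*Proof.* Put $\varepsilon=\beta^5$. For large $C_1$, we have $|U|\,\mathrm{poly}(\log n/\varepsilon)=\tilde O(n)$. If $D<(\log n/\varepsilon)^C$, store $G[U]$ and color it with $\lfloor\lambda(U)\rfloor+1$ colors.

Otherwise compute new tests for $U$, and apply Lemma 3.2 a total of $C_1$ times with $\lambda=\beta^2D$ and $Q=\lceil\beta D\rceil$. Each application multiplies $|U|$ by at most $\beta$. At the end, each test has at most $(\beta/4)^4D+2\varepsilon D$ uncolored elements. By (2), the spectral radius is at most $\beta^4D$. ∎

### 3.3 Saving Colors

A bucket can look like a union of cliques even when the graph has no near-clique. To rule this out, we use overlapping buckets, chosen after looking at part of the graph. Put $g=c/\log^6\Delta$ for a small constant $c$, and $\theta=g/32$.

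**Lemma 3.4.** *Let $G[U]$ be simple and have no $\xi$-near-clique. Let $\mathcal T$ be tests for $U$ with $D=\Delta$ and $\varepsilon\ge1/\mathrm{polylog}\,n$. With $O(1)$ passes, $\tilde O(n)$ space and $\lceil\theta\Delta\rceil$ colors, we can leave at most $(1-\theta-\theta g/2)\Delta$ elements of each test uncolored.*

*Proof.* Discard the tests smaller than $\Delta/2$. We may pad $U$ with isolated vertices so that $|U|\ge\Delta$. Add $U$ as an auxiliary test. Choose $M=2^b$ so that $t=\Delta/M$ is a sufficiently large $\mathrm{polylog}\,n$.

*Step 1: hashing.* For $h:U\to\mathbb F_2^b$ and $a\in\mathbb F_2^b$, let $E_a$ be the set of edges $uv$ with $h(u)+h(v)=a$. Let $d_a(v)$ be the degree of $v$ in $E_a$. For random $h$, the matching argument of Lemma 3.2 bounds each $\sum_{v\in T}d_a(v)$. Lemma 2.1, with $Z=\mathbb F_2^b$ and $B_T=2t|T|$, gives an $h$ with
$$\sum_{v\in T}d_a(v)\le(1+g/2)\,t|T|\quad\text{for all }a,T.\tag{4}$$
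We also require each fiber of $h$ to contain at most $2|T|/M$ elements of $T$. By (4) for $T=U$, each $E_a$ has $\tilde O(n)$ edges. Store $E_a$ for $a\in\{0,e_1,\dots,e_b\}$, where the $e_i$ are the unit vectors.

*Step 2: choosing walks.* For each stored $a$, define a symmetric substochastic matrix by
$$P_a(u,v)=1/\max\{t,d_a(u),d_a(v)\}\quad\text{for }uv\in E_a,$$
with all other entries zero. A string $s\in\{0,1\}^{2b}$ defines a walk $v_0,\dots,v_{2b}$, which may die along the way. Step $i$ uses $P_{a_i}$, where $a_i=s_ie_i$ and $e_{b+i}=e_i$. Write $A_j=a_1+\dots+a_j$, so that $h(v_j)=h(v_0)+A_j$.

Let $\pi_j(v,s)$ be the probability that $v_j$ exists and is adjacent to $v_0=v$. We select $k=O(g^{-2}\log n)$ strings $s^1,\dots,s^k$ such that, for $j\in\{b,2b\}$ and all $T$,
$$\frac1k\sum_i\sum_{v\in T}\pi_j(v,s^i)\le\mathbb E_s\sum_{v\in T}\pi_j(v,s)+g|T|.\tag{5}$$
Both sums are weighted edge counts with weights known from the stored edges, so one pass computes the right side. By Hoeffding's inequality, random strings satisfy (5) with $g/2$ in place of $g$. For each $j$, only edges in $k$ of the sets $E_a$ are active. Hence Lemma 2.1 applies with $B_T=2kt|T|$.

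Let $\mathcal S$ consist of the subspaces $\{0\}$ and $\mathrm{span}(e_i)$, together with all subspaces $\mathrm{span}(A_{j-1},A_j)$ of the selected strings. For each $S\in\mathcal S$, store $H_S=\bigcup_{a\in S}E_a$. A *bucket* is the preimage under $h$ of a coset of some $S\in\mathcal S$. We now know the subgraph induced by every bucket.

*Step 3: a fractional gain.* Let $\mathcal Z$ be the set of $z\in[0,4]^U$ for which some random independent set, always lying inside a bucket, contains each $v$ with probability $z_v/\Delta$. This set is compact, convex and closed under decreasing coordinates. We claim that
$$\text{some }z\in\mathcal Z\text{ has }\sum_{v\in T}z_v\ge(1+g)|T|\text{ for all }T.\tag{6}$$

Suppose not. By the minimax theorem, there is a probability distribution $f_v=\sum_{T\ni v}y_T$ with $\mathbb E_fz<1+g$ for all $z\in\mathcal Z$. By a small perturbation, we may assume $y>0$.

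Fix $S\in\mathcal S$, and put $t_S=|S|t$ and $x_v=(\deg_{H_S}(v)+1)/t_S$. By (4), $\mathbb E_fx\le1+g$. If a random independent set of $H_S$ has marginals $m_v$, restricting it to a random coset shows that $\min\{4,t_Sm\}\in\mathcal Z$. We use two such random sets.

First run the greedy independent set algorithm in a uniformly random order. Let $W_v$ count the induced paths $v,u,w$ in $H_S$ whose three vertices all have $x\le2$. The vertex $v$ is chosen if it comes first in its closed neighborhood $N[v]$. It is also chosen if, for one of these paths, the first three vertices of $N[v]\cup N[u]\cup N[w]$ are $w,u,v$ in that order. These events are disjoint, and each such union has at most $24t$ vertices. Therefore
$$\min\{3,1/x\}+t_SW/(24t)^3\in\mathcal Z.$$
Since $\min\{3,1/x\}\ge2-x+(x-1)^2/\max\{1,x\}$, the choice of $f$ and Cauchy–Schwarz give
$$\mathbb E_f|x-1|=O(\sqrt g),\qquad\mathbb E_fW=O(gt^2).\tag{7}$$

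Second, give each $v$ an exponential clock of rate $p_v=\sqrt{f_v}$, and choose $v$ if it comes first in $N[v]$. This has probability $1/\nu_v$, where $\nu_v=\sum_{u\in N[v]}p_u/p_v$. We have
$$\min\{3,t_S/\nu\}\ge2-\nu/t_S,\qquad\mathbb E_f\nu=t_S\,\mathbb E_fx-\sum_{uv\in H_S}(p_u-p_v)^2.$$
So the last sum is at most $2gt_S$. By Cauchy–Schwarz,
$$\sum_{uv\in H_S}|f_u-f_v|=O(t\sqrt g).\tag{8}$$

These bounds make $f$ nearly stationary. For $a\in\{0,e_i\}$, applying (7) to $\{0\}$ and $\mathrm{span}(e_i)$ gives $\mathbb E_f|d_a/t-1|=O(\sqrt g)$. On an edge of $E_a$, we have $1/t-P_a(u,v)\le\delta_u+\delta_v$, where $\delta_v=1/t-1/\max\{t,d_a(v)\}$. Also $d_a(v)\delta_v=(d_a(v)/t-1)_+$. Using the symmetry of $P_a$ and (8),
$$\|fP_a-f\|_1\le\frac3t\sum_{uv\in E_a}|f_u-f_v|+3\,\mathbb E_f|d_a/t-1|=O(\sqrt g).$$
Thus, for every string, if $v_0\sim f$ then the law of each $v_j$ is within $O(b\sqrt g)$ of $f$ in $\ell_1$. In particular, the walk dies with probability $O(b\sqrt g)$.

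Consider a selected string, and the first $j\ge2$ at which $v_j$ is not adjacent to $v_0$. The event $v_j=v_0$ has probability at most $1/t$. Otherwise $v_0,v_{j-1},v_j$ is an induced path in $H_S$, where $S=\mathrm{span}(A_{j-1},A_j)$. One of its vertices has $x>2$ with probability $O(b\sqrt g)$. Any specific path has probability at most $f_{v_0}/t^2$, so by (7) the remaining paths have total probability $O(g)$. Summing over $j$, the walk stays in $N(v_0)$ with probability $1-O(b^2\sqrt g)$.

By (5), for a *uniform* string, both $v_b$ and $v_{2b}$ are adjacent to $v_0$ with probability $1-O(b^2\sqrt g)$. The same bound holds for adjacency between $v_b$ and $v_{2b}$, because the law of $v_b$ is close to $f$ and the two halves of $s$ are independent.

The endpoints of each half of the walk determine that half of $s$. So a given triple $(v_0,v_b,v_{2b})$ has probability at most $f_{v_0}/(Mt)^2=f_{v_0}/\Delta^2$. Hence some neighborhood contains $(1-O(b^2\sqrt g))\Delta^2$ ordered adjacent pairs. For small $c$ it is a $\xi$-near-clique. This contradiction proves (6).

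*Step 4: rounding.* Take $\lceil\theta\Delta\rceil$ independent samples of the random set in (6), and give each sample a color. A vertex $v$ is covered with probability at least $\theta z_v-8\theta^2$. The expected coverage of $T$ is therefore at least $\theta(1+3g/4)|T|$. One sample covers at most $8t$ elements of an original test. By McDiarmid's inequality, w.h.p. all deviations are $O(t\sqrt{\Delta\log n})\le\theta g|T|/4$. Exhaustive search finds such a collection. ∎

### 3.4 Color and Pass Complexity

*Proof of Theorem 2.* Put $\beta=g^3$ and $\varepsilon=\beta^3$. Compute tests and apply Lemma 3.4. Each test now has at most $\mu_0=(1-\theta-\theta g/2)\Delta$ uncolored elements.

Given such a bound $\mu_i$, inequality (2) bounds the spectral radius by $\lambda_i=\mu_i+\varepsilon\Delta$. Lemma 3.2 with $Q=\lceil\lambda_i/2\rceil$ gives the next bound $\mu_{i+1}=\mu_i/2+\varepsilon\Delta$. After $O(\log\log\Delta)$ steps we have $\lambda_i\le\beta^2\Delta$, at a cost of $\mu_0+O(\beta\Delta)$ colors.

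The remainder is $\beta$-thin with $N=n\beta^{-C_1}=\tilde O(n)$, so Lemma 3.3 finishes it. The total number of colors is $(1-\theta g/2+O(\beta))\Delta\le\Delta-\Delta/\log^{13}\Delta$. ∎

## 4 The $(\Delta+1)$-Coloring Algorithm

### 4.1 High-Level Description and Techniques

A near-clique may need almost every color, so it cannot skip the fresh palettes that Lemma 3.3 spends. We therefore keep a small *pool* of each near-clique uncolored, and let the pool take up those colors afterwards.

The parameters are
$$\alpha=10^{-3},\qquad r=\lceil\Delta/\log^{13}\Delta\rceil,\qquad\gamma=\log^{-30}\Delta,\qquad\varepsilon=\xi\gamma,\qquad L=\lceil\ell/\xi\rceil,$$
where $\ell$ is a sufficiently large $\mathrm{polylog}\,n$. We call $r$ of the colors *reserved* and the other $\Delta+1-r$ *main*. Lemma 2.1 is invoked with a sufficiently small precision $1/\mathrm{polylog}\,n$.

**Algorithm 1.**

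1. Set a few vertices aside. Split the rest into dense *groups* and a set $V_s$ with no near-clique (Lemma 4.1).
2. Choose a pool in each group and a small set $F_s\subseteq V_s$ (Lemma 4.4).
3. Color $V_s\setminus F_s$ with main colors (Theorem 2).
4. Color the group vertices outside the pools with main colors, except for a small set $Y$ (Lemma 4.5).
5. Color $F_s\cup Y$ with a few reserved colors, and let the pools reuse those colors (Lemma 4.6).
6. Color the rest of the pools (Lemma 4.7).
7. Store all edges at the set-aside vertices, and color these vertices greedily.

### 4.2 Groups and Trials

An edge is *external* to a group if exactly one of its endpoints lies in the group.

**Lemma 4.1 (Groups).** *In $O(1)$ passes, we can set aside $O(nL/\Delta)$ vertices, contract some disjoint non-adjacent pairs, and partition the rest into $V_s$ and groups. The set $V_s$ contains no contracted vertex and no $\xi$-near-clique. Each group $K$ satisfies the following.*

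- **(G1)** *$S_K:=\Delta+1-|K|$ lies between $L$ and $O(\xi\Delta)$.*
- **(G2)** *Each vertex of $K$ has at most $4\alpha\Delta$ external edges. Each outside vertex has at most $(1-0.9\alpha)|K|$ edges to $K$.*
- **(G3)** *Every subset of $K$ with at least $0.9\Delta$ vertices has average external degree at most $S_K-L$.*

*Proof.* The edge estimates of Lemma 3.1 give a rule that accepts all $\xi$-near-cliques and only $2\xi$-near-cliques. Greedily take a maximal family of accepted sets with pairwise intersections at most $\Delta/2$. For each member $W$, let $K$ be the set of vertices with at least $(1-\alpha)\Delta$ neighbors in $W$.

These sets $K$ are disjoint. Since $\sum_{v\in W}(\Delta-\deg_W v)=O(\xi\Delta^2)$, we have $|K\triangle W|=O(\xi\Delta)$. So there are $O(n/\Delta)$ of them. Misra–Gries on the pairs $(v,W)$ with $O(n)$ counters, followed by a counting pass, identifies them. By maximality, every $\xi$-near-clique meets some $K$. Let $V_s$ consist of the vertices in no $K$.

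Fix $K$ and let $k=|K|$. Each member has at most $2\alpha\Delta$ external edges and at most $2\alpha\Delta$ non-neighbors in $K$. Let $\bar a=O(\xi\Delta)$ be the average number of such non-neighbors.

We find $\mu=\lceil2\bar a\rceil$ disjoint non-adjacent pairs. While we have fewer than $2\bar a$ pairs, the unpaired vertices span at least $\bar ak/2-8\alpha\bar a\Delta\ge\bar ak/4$ non-edges. Number the vertices, and classify pairs by their sum modulo $k$. Each class is a matching. One pass finds a class with at least $\bar a/4$ of these non-edges, and another pass lists them. Eight repetitions suffice.

Contract $\mu$ pairs and set aside $L$ vertices of $K$. An original vertex with $a_v$ non-neighbors in $K$ has external degree at most $\Delta+1-k+a_v$. So the average in (G3) is at most
$$\Delta+1-k+O(\xi)\mu+1.2\,\bar a\le\Delta+1-k+\mu=S_K-L.$$
Properties (G1) and (G2) follow from the bounds above. ∎

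From now on we work in the contracted graph, without the set-aside vertices. Compute tests $\mathcal T$ for it with $D=2\Delta$ and precision $\gamma$.

Let $s_K$ be the average number of edges from a vertex of $K$ to $V_s$, and let $d_K$ be the average number to other groups. Define
$$\sigma_K=d_K+\gamma s_K+L=O(\xi\Delta),\qquad m_K=\lfloor\min\{\sigma_K,r\}/2\rfloor.$$
The *margin* $m_K$ is, up to a constant factor, the number of reserved colors that $K$ can afford to waste.

In a *trial*, each group has a square table, possibly empty. A cell holds at most two *proposals* $(v,c)$, where $v$ is a vertex of the group and $c$ is a color. No proposal occurs in two cells, and each transversal mentions each vertex and each color at most once. All nonempty tables have side $\Theta(N)$ for a common $N$. Each vertex appearing in a table has $O(N)$ external edges to other such vertices.

Every group picks a transversal. A *clash* at $v$ is an external edge $vu$ such that $v$ proposes a color that $u$ has or proposes. A proposal with a clash *fails*. Let $\mu(X)$ be the expected number of clashes at $X$ under independent uniform transversals. Let $R_K$ count the external edges of $K$ that could be clashes at its vertices.

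**Lemma 4.2 (Trials).** *Given a trial and a vertex set $Y$, in $O(1)$ passes we can choose transversals and identify the failed proposals so that:*

1. *each group $K$ has at most $(1+\varepsilon)\mu(K)+\varepsilon R_K/\Delta+\ell$ failed proposals;*
2. *for each test $T$, at most $(1+\varepsilon)\mu(T\cap Y)+\gamma\Delta$ elements of $T\cap Y$ make a failed proposal;*
3. *for each test $T$, the number of elements of $T\setminus Y$ making a proposal is at most twice its expectation plus $\ell$.*

The proof is in Appendix A. Since $R_K=O(\Delta\sigma_K/\gamma)$ and $R_K=O(\Delta^2)$, the additive error in part 1 satisfies
$$\varepsilon R_K/\Delta+\ell=O(\min\{\xi m_K,\ \gamma\Delta\}).\tag{9}$$

To *offer* a set of colors to a set of vertices, we use the table with one row per color, one column per vertex, and the corresponding proposal in each cell. We pad it with empty rows or columns to make it square, and adopt every proposal that does not fail.

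**Lemma 4.3 (Thinning).** *Take subsets $K'$ of size $\Theta(N)$ from some groups. Suppose each of their vertices has $O(N)$ edges to the other subsets, with average $d'_K$ over $K'$. Sample their vertices independently at rates $\Theta(q)$, where $q^2\ge1/\Delta$ and $qN\ge\log^2n$. W.h.p., each sample has $1\pm o(1)$ times its expected size, and average degree $O(qd'_K+\log n)$ into the other samples. Lemma 2.1 can enforce this with $M=O(\Delta)$.*

*Proof.* Fix $K'$ and expose the other samples first. By Chernoff's bound, they receive $O(qNd'_K+N\log n)$ edges from $K'$, and $O(qN)$ from any one vertex. Now expose the sample of $K'$. A second Chernoff bound leaves $O(q^2Nd'_K+qN\log n)$ edges. Use this quantity as the target and budget of $K$, and make the sizes a side condition. ∎

### 4.3 Detailed Algorithm and Proof of Correctness

**Lemma 4.4 (Pools).** *In $O(1)$ passes, we can choose $F_s\subseteq V_s$ with $|T\cap F_s|=O(\gamma\Delta)$ for every test, and split each group into a pool of size $p_K=r-m_K$ and a bulk $K^\circ$, so that:*

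- **(P1)** *each pool vertex has $O(\xi m_K)$ edges to other pools;*
- **(P2)** *the pool has $O(\sigma_Kr)$ edges to $F_s$ and to other groups;*
- **(P3)** *only $O(\xi\sigma_K)$ outside vertices have more than $(1-\alpha/2)p_K$ edges to the pool;*
- **(P4)** *$|K^\circ|+x_K\le\Delta+1-r-0.4\sigma_K$, where $x_K$ is the average number of edges from a bulk vertex to $V_s\setminus F_s$.*

*Proof.* Sample $F_s$ at rate $\gamma$, and sample $\hat K\subseteq K$ at rate $(1+\alpha/5)p_K/|K|$. The bound on $|T\cap F_s|$ is a side condition. By Chernoff's bound and (G2), the following hold w.h.p., along with the conclusion of Lemma 4.3.

- (a) $\hat K$ has $O(\sigma_Kr)$ edges to $F_s$ and to other groups.
- (b) $K$ has at most $|K|((1-\gamma)s_K+O(\xi\sigma_K))$ edges to $V_s\setminus F_s$.
- (c) Every outside set $X$ with $|X|\le\Delta$ has at most $(1-0.6\alpha)p_K|X|$ edges to $\hat K$.

Apply Lemma 2.1 with groups as coordinates. Use $M=\Delta$ for (a), and $M=1$ for (b) and (c). For (c), the index set consists of the sets $X$, so $\Lambda=O(\Delta\log n)$. The selected seed satisfies (a) and (b) with larger constants, and (c) with additive error $\xi\sigma_Kp_K$.

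Let the pool consist of the $p_K$ vertices of $\hat K$ with the fewest edges to other samples. A constant fraction of $\hat K$ is left out. By Markov's inequality, each pool vertex has $O(rd_K/\Delta+\log n)=O(\xi m_K)$ such edges. This is (P1). Conditions (a) and (c) give (P2) and (P3).

By (a) and (b), a bulk vertex has on average at least $\sigma_K-L-o(\sigma_K)$ edges to $F_s$ and to other groups. Then (G3) gives $x_K\le S_K-(1-o(1))\sigma_K$. Since $|K^\circ|=\Delta+1-S_K-r+m_K$ and $m_K\le\sigma_K/2$, we obtain (P4). ∎

Now color $V_s\setminus F_s$ with main colors, using Theorem 2.

**Lemma 4.5 (Bulks).** *In $O(\log\log\Delta)$ passes, we can extend the coloring to the bulks using main colors, except for a set $Y$ with $|Y\cap K|=O(\xi m_K)$ for all groups and $|Y\cap T|=O(\gamma\Delta)$ for all tests.*

*Proof.* All groups act in parallel; fix one and drop its subscripts. Give an outside vertex $u$ the weight $w_u=e(u,K^\circ)/|K^\circ|$, where $e(\cdot,\cdot)$ counts edges. Call a main color *crowded* if the vertices of $V_s$ with that color have total weight above $\alpha$. There are at most $x/\alpha=O(\xi\Delta)$ crowded colors. In every trial below, each proposal has probability at most $2/\Delta$.

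*Crowded colors.* Offer the crowded colors to $K^\circ$. The expected number of clashes is at most $x$ with $V_s$, and $O(\xi\sigma)$ with other groups. By Lemma 4.2, at most $x+O(\xi\sigma)$ crowded colors stay unused. Let $W$ be the set of bulk vertices still uncolored. Then $|W|=(1-O(\xi))\Delta$, and by (P4) there are at least $|W|+\sigma/3$ uncrowded main colors.

*Uncrowded colors.* Offer $|W|$ uncrowded colors to $W$. This leaves $O(\xi\Delta)$ vertices of $W$ uncolored. Let $Y$ denote the current set of uncolored bulk vertices in all groups.

*Repair rounds.* The *traffic* of a color $c$ is the sum of $w_u$ over all proposals $(u,c)$ made so far by other groups. We will maintain that only $o(\sigma)$ colors have traffic above $7\alpha$. We can therefore give each $v\in Y\cap K$ its own color $c_v$ that is uncrowded, is unused in $K$, and has traffic at most $7\alpha$.

Form a table whose columns are the colored vertices $w\in W$, and whose nonempty rows are the vertices $v\in Y\cap K$. Cell $(v,w)$ proposes the current color of $w$ for $v$, and $c_v$ for $w$. If the first proposal fails, nothing changes. Otherwise $v$ takes the color of $w$. Then $w$ takes $c_v$ if the second proposal succeeds, and becomes uncolored if it fails. The coloring stays proper.

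By (G2), the first proposal of a row has at most $9\alpha$ expected clashes. The second has at most $(1+o(1))8\alpha+O(\xi)\le9\alpha$. By Lemma 4.2 and (9), the new uncolored set $Y'$ satisfies
$$|Y'\cap K|\le\tfrac12|Y\cap K|+O(\min\{\xi m_K,\gamma\Delta\}),$$
$$|Y'\cap T|\le\tfrac12|Y\cap T|+O\bigl(\max_K|Y\cap K|+\gamma\Delta\bigr).$$
So $k=O(\log\log\Delta)$ trials in total give the stated bounds.

*Controlling traffic.* Let $\Psi=\sum_c(\mathrm{traffic}(c)-6\alpha)_+$. Vertices of other groups have weight at most $5\alpha$ each, and at most $2\sigma$ in total. So at any time, only $O(k\sigma)=O(k\xi\Delta)$ colors have traffic above $\alpha$.

Reveal a random trial one group at a time. A proposal can raise $\Psi$ only by landing on one of those colors. Hence the expected increase of $\Psi$ is $O(k\xi\sigma)$.

For concentration, give each row and column the weight of the vertex labeling it, or zero if there is none. Repeatedly reveal the partner of the heaviest unrevealed row or column. Two outcomes can be coupled by a switch involving only unrevealed rows and columns, which changes $\Psi$ by at most a constant times the current weight. Azuma's inequality bounds the deviation by $O(\sqrt{\sigma\log n})=O(\xi\sigma)$ w.h.p.

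Finally, $\Psi$ is the maximum of $\sum_{c\in C}(\mathrm{traffic}(c)-6\alpha)$ over color sets $C$. A bound on $\Psi$ is thus a linear system with groups as coordinates, $M=1$ and $\Lambda=\Delta+1$. We impose it on the seed selected in Lemma 4.2. Throughout, $\Psi=O(k^2\xi\sigma)=o(\sigma)$, which gives the required bound on traffic. ∎

An arbitrary coloring of $F_s\cup Y$ could make more than $m_K$ colors unusable for a pool. The next lemma prevents this by splitting the color classes at several scales.

**Lemma 4.6 (Leftovers).** *In $O(\log\log\Delta)$ passes, we can color $F=F_s\cup Y$ and some pool vertices so that $P_0\ge r/2$ reserved colors remain fresh, and each group has at most $P_0-0.8m_K$ uncolored vertices.*

*Proof.* By (2), $\lambda(F)=O(\gamma\Delta)$. Lemma 3.3 partitions $F$ into $O(\sqrt\gamma\,\Delta)$ independent classes. Let $k$ be a large constant. A vertex in class $c$ picks $i\in[k]$ uniformly, then $j\in[2^i]$ uniformly, and takes the color $(c,i,j)$. This uses $Q\le\xi r$ reserved colors. Put $P_0=r-Q$.

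It suffices for each pool to use all but $m_K/5$ of these $Q$ colors. If $\sigma_K\ge r$, it can skip them all. So fix a group with $m_K=\lfloor\sigma/2\rfloor$, where $\sigma=\sigma_K$.

Give $u\in F\setminus K$ a weight $w_u\le4$, equal to its number of edges to the pool divided by $p_K$. By (P2), the total weight is $O(\sigma)$. The *load* of a color is the weight of its vertices. In one pass, compute the weight $ky_c$ of each class $c$. The pool discards all colors $(c,i,j)$ with $2^i\le y_c$. There are at most $2\sum_cy_c=O(\sigma/k)$ of them.

Let $\Psi$ be the sum of $(\mathrm{load}-1+3\alpha/8)_+$ over the other colors. Reveal the random choices one vertex at a time. By (P3), vertices of weight above $1-\alpha/2$ add $O(\xi\sigma)$ to $\Psi$. Any other vertex raises $\Psi$ only if its color already has load above $\alpha/8$. By Markov's inequality, this has probability at most
$$\frac1k\sum_{i:\,2^i>y_c}\frac{8y_c}{\alpha2^i}\le\frac{16}{\alpha k}.$$
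Thus $\mathbb E\Psi=O(\sigma/k+\xi\sigma)$, and McDiarmid's inequality gives the same bound w.h.p. Enforce it for all groups by Lemma 2.1, as in the previous proof.

Compute the loads in another pass. The pool discards the colors of load above $1-\alpha/4$, which adds at most $8\Psi/\alpha$ discards. It also discards the $O(\xi m_K)$ colors used by $Y\cap K$. For large $k$, it discards at most $m_K/10$ colors in total.

Repeatedly offer the remaining unused colors among the $Q$ to the uncolored pool vertices. There are always at least $(1-2\xi)p_K$ such vertices. So a color has at most $\mathrm{load}/(1-2\xi)$ expected clashes with $F$. By (P1), other pools add $O(\xi\sigma)$ expected clashes in total.

The first trial therefore leaves $O(\sigma)$ offered colors unused. Each later trial multiplies this number by at most $1-\alpha/8$ and adds $O(\xi\sigma)$. After $O(1)$ trials, at most $m_K/10$ remain. ∎

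Each group's margin is now much larger than its external degrees among uncolored vertices.

**Lemma 4.7 (Finishing the pools).** *The remaining pool vertices can be colored with the $P_0$ fresh colors in $O(\log\log\Delta)$ passes.*

*Proof.* For a large constant $C$, define
$$\delta_0=C\xi,\qquad\delta_{j+1}=\delta_j^{1.1},\qquad P_{j+1}=\lceil\delta_j^{1/8}P_j\rceil.$$
Let $J=O(\log\log\Delta)$ be the first index with $P_J<\sqrt\Delta$. For $j<J$, we have $P_j=\Theta(P_0(\delta_j/\delta_0)^{5/4})$. Hence $\delta_j\ge\Delta^{-0.41}$ and $\delta_jP_j\ge\ell$.

Stage $j$ begins with $P_j$ fresh colors. The uncolored vertices lie in sets $K_j\subseteq K$, and in sets $F_0,\dots,F_{j-1}$ of earlier failures. Each nonempty $K_j$ satisfies two invariants:

- $|K_j|\le P_j-m_K/2$, and in particular $m_K\le2P_j$;
- each vertex of $K_j$ has at most $\delta_jm_K+\ell$ edges to the corresponding sets of other groups.

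Both hold for $j=0$, by Lemma 4.6 and (P1). A stage $j<J$ has four steps.

1. Each $F_i$ with $i<j$ performs one round of its own coloring process, described below, on separate fresh colors. Together these rounds use $Q_j=o(P_j)$ colors.
2. Each group with $|K_j|>P_j/2$ offers these colors to $K_j$, omitting those just taken by its own vertices.
3. Fix a set $\mathcal C$ of $P_j-Q_j-P_{j+1}$ fresh colors. Let $u_K$ be the number of vertices of $K_j$ still uncolored. If $u_K\le|\mathcal C|$, put $K_{j+1}=\emptyset$. Otherwise apply Lemma 4.3 to these vertices at rate $3P_{j+1}/u_K$. Let $K_{j+1}$ consist of the $u_K-|\mathcal C|$ sampled vertices with the fewest edges to other samples.
4. Offer $\mathcal C$ to the uncolored vertices of $K_j\setminus K_{j+1}$. The vertices that fail, over all groups, form $F_j$.

*The invariants.* The colors in step 4 are fresh, so Lemma 4.2 gives
$$|F_j\cap K|=O(\delta_jm_K+\ell)=O(\xi m_K).\tag{10}$$
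By (P1) and (9), $O(\xi m_K)$ proposals fail in step 2. Over all stages, the failed and omitted colors of step 2 therefore number $O(J\xi m_K)=o(m_K)$.

A group that skips step 2 has $K_{j+1}=\emptyset$. For a surviving group, $P_j-|K_j|$ decreases by exactly the number of failed and omitted colors. It starts at $0.8m_K$ or more, so the first invariant persists.

In particular, $K_{j+1}$ takes at most half of its sample. By Markov's inequality, its degrees are
$$O\bigl(\delta_j^{1/8}(\delta_jm_K+\ell)+\log n\bigr)\le\delta_{j+1}m_K+\ell.$$
This is the second invariant.

*The process for $F_j$.* By (10) and the invariants, $G[F_j]$ has degrees $O(\delta_jP_j)$ and has $O(\delta_jn)$ vertices. Put $D=\lceil\delta_j^{1/2}P_j\rceil$ and $\beta=\delta_j^{1/5}$, so that $\lambda(F_j)\le\beta^2D$.

Its first round, in stage $j+1$, applies Lemma 3.2 a constant number of times with $Q=D$. The precision is $\delta_j^{c}$, where $c>0$ is small enough for the space to be $\tilde O(n)$. Each application shrinks $|F_j|$ by a factor $\delta_j^{\Omega(1)}$, so $F_j$ becomes $\beta$-thin with $N=n$. If $D$ is too small for that lemma, we store and color $G[F_j]$ instead.

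Each later round is one application of Lemma 3.3. The round in stage $j+2+i$ uses $O(\beta^{2^i}D)$ colors, whereas
$$P_{j+2+i}\ge P_j\,\delta_j^{(1.1^{i+2}-1)/0.8}.$$
Comparing exponents, every round of $F_j$, including the first, uses an $O(\delta_j^{3/8})$ fraction of the current palette. Since $\sum_j\delta_j^{3/8}=o(1)$, the bound in step 1 holds.

*The last stage.* In stage $J$, run all these processes to completion in parallel. This takes $O(\log\log\Delta)$ passes. Their palettes decrease geometrically, so they use $o(P_J)$ colors in total. Then perform step 2.

There remain $O(n/\sqrt\Delta)$ uncolored vertices, of degree $O(\sqrt\Delta)$ among themselves. Store the graph they induce. Each group has $\Omega(m_K)$ more fresh colors than uncolored vertices, and each of these vertices has $O(\xi m_K)$ uncolored external neighbors. Greedy coloring finishes. ∎

### 4.4 Space and Pass Complexity

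*Proof of Theorem 1.* Steps 1–6 of Algorithm 1 properly color the contracted graph with $\Delta+1$ colors. The contracted pairs are non-adjacent, so expanding them keeps the coloring proper. The set-aside vertices have $O(nL)$ incident edges, which step 7 stores. Each has at most $\Delta$ neighbors, so greedy extension succeeds.

Steps 1, 2 and 7 take $O(1)$ passes, and each other step takes $O(\log\log\Delta)$. Every system introduced in this section has $\tilde O(n/\Delta)$ coordinates and $M\Lambda=\tilde O(\Delta)$, so Lemma 2.1 uses $\tilde O(n)$ space. Each group needs $\tilde O(\Delta)$ further bits. At most $O(\log\log\Delta)$ processes from Lemma 3.3 run at once. The total space is $\tilde O(n)$. ∎

## A Deferred Proofs of Technical Lemmas

### Proof of Lemma 2.1

We use three known facts. All the $\sigma$'s below are independent uniform signs.

- **Contraction [Mau16].** If $|\varphi_e(y)-\varphi_e(y')|\le\|u_e(y)-u_e(y')\|_2$ for vector-valued maps $u_e$, then
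$$\mathbb E\sup_y\sum_e\sigma_e\varphi_e(y)\le\sqrt2\,\mathbb E\sup_y\sum_{e,j}\sigma_{e,j}u_e(y)_j.$$
- **Convex concentration [BLM13].** A convex $R$-Lipschitz function of independent signs exceeds its mean by $s$ with probability at most $\exp(-s^2/8R^2)$.
- **Expander walks [AKSz87].** On an explicit constant-degree expander, a random walk of length $k$ misses a given set of density at least $1/2$ with probability $2^{-\Omega(k)}$.

Let $\eta=\varepsilon/(C\log n)$, and let $H=\Lambda\cdot\mathrm{poly}(\rho\log n/\varepsilon)$ be large.

*Halving a batch.* Consider a batch of items in which every coordinate that appears is involved at least $MH$ times. Fix $\omega,z$, and put $c_j=a_j+d_j/M\ge H$, computed within the batch. Keep each item with probability $1/2$ and double its weight. This changes $\Phi(y)$ by $\sum_e\sigma_e\varphi_e(y)$.

By homogeneity, we may restrict to $\sum_jc_jy_j\le1$. By contraction, the expected supremum of the change, in either direction, is at most
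$$\mathrm{poly}(\rho)\cdot\mathbb E\max_j\frac1{c_j}\Bigl|\sum_{e\text{ active},\,j\in J(e)}\sigma_{e,j}\Bigr|\le\mathrm{poly}(\rho)\sqrt{\frac{\log n}{H}}.$$
Also $\sum_e\varphi_e(y)^2\le\rho^3\sum_ja_jy_j^2\le\rho^3/H$. Apply convex concentration, Chernoff's bound, and a union bound over $z$. For each fixed seed, w.h.p. the new quantities satisfy
$$|\Phi'(y)-\Phi(y)|\le\eta\sum_jc_jy_j,\qquad|a'_j-a_j|\le\eta c_j,\qquad|d'_j-d_j|\le\eta d_j\tag{11}$$
for all $z,y,j$.

So, given a list of $\mathrm{poly}(n)$ seeds, some halving satisfies (11) for every listed seed and for all but an $n^{-4}$ fraction of all seeds. We find it by enumerating halvings, seeds, indices and vectors $y$. By the Lipschitz condition, a grid with $O(\log n)$ bits per coordinate suffices for $y$. The search therefore fits in the stated space.

*Merge and reduce.* Keep one buffer for each weight $2^i$. When a buffer holds $2|J|MH$ items, repeatedly put aside all items of any coordinate that is involved fewer than $MH$ times among those remaining. At least half of the items remain, and they form a batch. Halve it and move the survivors to the next buffer. The items put aside stay where they are.

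There are $O(\log n)$ buffers and at most $n^3$ halvings. Each item enters at most one batch per level. Summing (11) over batches and levels shows that the final sample approximates the whole stream as in (11), with $\varepsilon/10$ in place of $\eta$. This holds for every listed seed and for all but a $1/n$ fraction of all seeds.

*Choosing the list.* Say that a sample *accepts* a seed if the side conditions hold and, for all $z,y,j$,
$$a'_j\le1.5B_j,\qquad\Phi'(y)\le\sum_j(\tau_j+\varepsilon B_j/2)y_j.$$
The final sample accepts every good seed for which it is accurate. So it accepts at least half of all seeds.

If a sample occupies $s$ bits, there are at most $2^s$ possible accepted sets. By a union bound, some expander walk of length $O(s)$ on the seeds meets all of those with density at least $1/2$. Such a walk has an $(\tilde O(n)+O(s))$-bit description. We find one by exhaustive search before the pass, and use it as the list.

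After the pass, output an accepted seed from the list. The sample is accurate for this seed, which gives all the claimed bounds. For several systems, keep one sample per system and require joint acceptance. ∎

### Proof of Lemma 2.2

Split the rows of every table evenly into $\lceil4/\varepsilon\rceil$ batches. Fix a batch index and reveal those rows, in all tables, one at a time. Each row still has at least a $1-\varepsilon/4$ fraction of its columns available. Its conditional mean is thus at most $1/(1-\varepsilon/4)$ times its unconditional mean.

Chernoff's bound remains valid under such bounds on conditional means. So w.h.p. the batch contributes at most $1+\varepsilon$ times its mean, plus $O(\theta\varepsilon^{-1}\log n)$. Sum over the batches. ∎

### Proof of Lemma 4.2

For each group, run Misra–Gries with $\Delta\ell$ counters on the pairs $(v,\text{color of }u)$, over those of its $R_K$ edges $vu$ with $u$ colored. Every listed pair is a proposal known to fail. Count it as a single clash, and ignore the edges that produce it. This does not increase any expectation, and the resulting count still bounds the number of failures. Every unlisted pair has multiplicity at most $R_K/(\Delta\ell)$.

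Let $X$ be a group or a set $T\cap Y$, and take random transversals. Recall that a vertex occurs at most $\rho=\mathrm{polylog}\,n$ times in the tests. The clashes at $X$ with colored neighbors form a sum as in Lemma 2.2, with entries $O(\rho)\max\{1,R_K/(\Delta\ell)\}$ in the table of $K$.

For clashes between two proposals, number the groups in binary. Classify a directed edge $vu$ by the first bit in which the two group numbers differ, and by the value of that bit at $v$. This gives $O(\log n)$ classes. In each class, the tails and the heads lie in disjoint collections of groups.

Fix a class and reveal the transversals on the head side. W.h.p., each tail has $O(\log n)$ edges to vertices proposing any one color. Indeed, this count has mean $O(1)$ and is a sum of independent bounded terms, one per group. Lemma 2.2 therefore applies to the tail side, with entries $O(\rho\log n)$.

The conditional mean in that application is itself a sum over the chosen cells on the head side. A proposal $(u,c)$ contributes
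$$\sum_{v\in X\cap N(u)}\Pr[v\text{ proposes }c]=O(\rho),$$
where the sum runs over the edges of the class. So Lemma 2.2 bounds the conditional mean as well.

Add these estimates, using a small constant multiple of $\varepsilon$ in Lemma 2.2. For large enough $\ell$, parts 1 and 2 hold w.h.p. with half of the stated error terms. For part 2 we use $R_K=O(\Delta^2)$. Part 3 follows directly from Lemma 2.2 and is a side condition.

The values $\mu(X)$ and $R_K$ are sums over edges, so one pass computes them. Apply Lemma 2.1 with the sets $X$ as coordinates, clashes as active items, and $M=\Delta$. Each target is the bound just proved, minus the known contribution of the listed pairs. Each budget is that bound plus $R_K/\Delta$ for a group, or plus $O(\Delta)$ for a test. A last pass identifies the failed proposals. ∎
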